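\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{mathtools}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ent}{\mathbf{H}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{Simple groups of bounded exponent without the classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Brauer--Fowler theorem bounds the order of a finite simple group by the order of an involution centralizer,
and it does so without any list of simple groups. We prove, also without such a list, that the order of a finite simple group
is bounded in terms of its exponent. This removes the classification of finite simple groups from the solution of the
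restricted Burnside problem. The odd order theorem is not used either.
\end{abstract}

\section*{Introduction}

The model for finiteness theorems about simple groups is the following result of 1955.
\medskip

\noindent\textbf{The Brauer--Fowler theorem}~\cite{BF}
\emph{Only finitely many finite simple groups have an involution whose centralizer has a prescribed order.}
\medskip

It has many descendants. Hartley~\cite{H} replaced the involution by an automorphism of any given order.
Skresanov~\cite{S} replaced the order of the centralizer by the number of involutions in it, as Strunkov had asked.
Dioguardi Burgio, Ersoy and Salati~\cite{DES} treated elements of odd prime order, with an additional bound on the exponent of the centralizer.
All three results rely on the classification of finite simple groups (CFSG), which is applied family by family.

The same is true of another finiteness statement of this kind, on which a famous problem depends.
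\medskip

\noindent\textbf{The restricted Burnside problem.}
\emph{Is the order of a finite \(d\)-generator group of exponent \(n\) bounded in terms of \(d\) and \(n\)?}
\medskip

Hall and Higman~\cite{HH} reduced the problem to prime power exponents, assuming certain properties of simple groups.
The main assumption is that only finitely many of them have a given exponent. Zelmanov~\cite{Z1,Z2} settled the prime power case.
The assumption follows from CFSG (see~\cite{J,AKL}), and the classification has remained a part of the solution ever since;
see~\cite[Section~4]{BHM} for a recent statement to this effect. We show that it is not needed.

\begin{theorem}[without CFSG]\label{main}
For every \(n\) there are only finitely many finite simple groups of exponent dividing \(n\).
Every simple locally finite group of finite exponent is finite.
\end{theorem}

\begin{corollary}[without CFSG]\label{rbp}
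The restricted Burnside problem has a positive solution for every exponent.
\end{corollary}

What is new here is the independence from the classification. We use no recognition theorem for simple groups, nor the odd order theorem,
the \(Z^*\)-theorem or the Schreier conjecture. Apart from textbook material, we need three results.
\begin{itemize}
\item[(Z)] The restricted Burnside problem has a positive solution for prime power exponents~\cite{Z1,Z2}.
\item[(HH)] The Fitting height of a finite soluble group is bounded in terms of its exponent~\cite{HH}.
\item[(Y)] For distinct primes \(q,r_1,\dots,r_k\) there is a constant \(C\) such that every \(u=\prod r_i^{e_i}\ne1\), \(e_i\in\mathbb Z\),
satisfies \(v_q(u-1)\le C\log(2+\max|e_i|)\), where \(v_q\) is the \(q\)-adic valuation~\cite{Y}.
\end{itemize}

The proof plays two estimates against each other. Let \(G\) be a very large simple group of exponent \(n\), and let \(N=\log|G|\).
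An entropy inequality shows that the logarithm of the index of any Sylow subgroup grows faster than \(\sqrt N\) times any power of \(\log N\).
On the other hand, (Y) shows that \(G\) is generated by elements which move a Sylow subgroup very little.
Local analysis then proves that, for a suitably chosen \(G\), some Sylow subgroup has smaller index than the first estimate allows.

Several ideas are borrowed. For the natural action of the symmetric group, our entropy inequality is due to Bristiel and Caputo~\cite{BC}.
Our proof uses the doubling method of~\cite{GN} and a chain rule like that of~\cite{GGMT}.
Lemma~\ref{traj} is a probabilistic form of an argument of Ab\'ert~\cite{Ab}, and we combine it with mixing in quasirandom groups~\cite{Gow}.
The local analysis adapts signalizer functors~\cite{GW}, terminal components~\cite{As} and the critical pairs of the amalgam method~\cite{Go}.
Lemma~\ref{span} imitates the Sauer--Shelah lemma.

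Our method does not remove CFSG from the centralizer theorems quoted above. It also leaves the following question, since the application of (Y)
needs only the set of prime divisors, while other steps need the exponent.
\medskip

\noindent\textbf{Open problem.}
\emph{Prove without CFSG that only finitely many finite simple groups have a given set of prime divisors.}

\section*{Proof}

Until the last step all groups are finite of exponent dividing \(n\). Logarithms are natural, and \(c\) denotes positive constants depending only on \(n\).
We write \(A^\#=A\setminus\{1\}\), and call a subgroup of index \(q\) in an elementary abelian \(q\)-group a hyperplane.
We freely use coprime action, Thompson's \(P\times Q\) lemma, the Baer--Suzuki theorem, and the basic properties of
components and of \(F^*(H)=F(H)E(H)\); see~\cite{KS}.

\step{Step 1. Subgroups of small index.}
In this step \(G\) is a quasiprimitive permutation group on \(\Omega\), that is, its nontrivial normal subgroups are transitive. It acts on the left.
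Put \(N=\log|G|\) and \(m=\log|\Omega|>0\). For \(A\le G\) and \(\omega\in\Omega\) put \(\iota(A,\omega)=\log(|\Omega|/|A\omega|)\).

\begin{lemma}\label{entropy}
(a) For every \(A\le G\) we have \(\E_\omega\,\iota(A,\omega)\le \frac mN\log|G:A|\).

(b) For every nontrivial irreducible complex \(G\)-module \(V\) we have \(\dim V^{G_\omega}\le\frac mN\dim V\).
\end{lemma}
\begin{proof}
Let \(\ent\) denote Shannon entropy. For a \(G\)-valued random variable \(X\) put \(F(X)=\E_\omega\ent(X\omega)\) and \(\Phi(X)=\frac mN\ent(X)-F(X)\).
Let \(X,Y\) be independent maximizers of \(\Phi\), and let \(Z=XY\). The chain rule gives
\begin{gather*}
F(Y)+F(X)=\E_\omega\ent(Y\omega,Z\omega)\ge F(Z)+\E_zF(Y\mid Z=z),\\
\ent(X)+\ent(Y)=\ent(Z)+\ent(Y\mid Z).
\end{gather*}
So \(\Phi(X)+\Phi(Y)\le\Phi(Z)+\E_z\Phi(Y\mid Z=z)\), and \(Z\) is a maximizer too.

Note that \(\Phi\) is invariant under left and right translations. Take a maximizer \(X\) of largest entropy, with \(1\) in its support, and an independent copy \(X'\).
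Then \(\ent(XgX')=\ent(X)\) for all \(g\in G\). By strict concavity, \(Xgx\) and \(Xg\) have the same law for every \(x\) in the support.
Thus \(X\) is invariant under the normal closure of its support, so it is uniform on a normal subgroup. This subgroup is trivial or transitive, whence \(\Phi(X)\le0\).
Therefore every random variable \(X\) satisfies
\[ \E_\omega\bigl(m-\ent(X\omega)\bigr)\le\tfrac mN\bigl(N-\ent(X)\bigr). \]

For (a), take \(X\) uniform on \(A\). For (b), let \(X\) have density \(1+\varepsilon f\), where \(f\ne0\) is a real function in the span of the matrix coefficients of \(V\) and its dual.
The terms of order \(\varepsilon^2\) give \(\E_\omega\|fe_\omega\|^2\le\frac mN\|f\|^2\), where \(e_\omega\) is the averaging idempotent of \(G_\omega\).
The central element \(\E_\omega e_\omega\) multiplies \(f\) by \(\dim V^{G_\omega}/\dim V\).
\end{proof}

\begin{lemma}\label{traj}
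There are no numbers \(a_0=0\), \(a_1,\dots,a_n<m\) with the following property: for each \(j<n\) and each pointwise stabilizer \(A\) of \(j+1\) points, not necessarily distinct,
the proportion of \(\omega\) with \(\iota(A,\omega)>a_{j+1}\) is at most \(e^{-a_j}/2n\).
\end{lemma}
\begin{proof}
Choose \(g\in G\) and \(\omega_0\in\Omega\) uniformly and independently. Put \(\omega_j=g^j\omega_0\) and \(\iota_j=\iota(G_{\omega_0\dots\omega_{j-1}},\omega_j)\).
Given \(\omega_0,\dots,\omega_j\), the element \(g\) is uniform on a left coset of \(G_{\omega_0\dots\omega_{j-1}}\), so \(\omega_{j+1}\) is uniform on a set of density \(e^{-\iota_j}\).
Hence the event \(\iota_j\le a_j\), \(\iota_{j+1}>a_{j+1}\) has probability at most \(1/2n\).
But one of these \(n\) events always occurs, because \(\iota_0=0\), while \(\omega_n=\omega_0\) gives \(\iota_n=m\).
\end{proof}

\begin{proposition}\label{index}
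(a) We have \(m\ge\sqrt N/3n\).

(b) Let \(G\) be simple and let \(\Omega=G/P\) for a Sylow \(p\)-subgroup \(P\). If \(N\) is large in terms of \(n\) and a constant \(C\), then \(m>\sqrt N(\log N)^C\).
\end{proposition}
\begin{proof}
Put \(\lambda=m^2/N\). A stabilizer \(A\) of at most \(n\) points has \(\E_\omega\iota(A,\omega)\le n\lambda\).
If \(\lambda\le1/9n^2\), then Markov's inequality contradicts Lemma~\ref{traj} with \(a_1=\dots=a_n=1/2\). This proves (a).

For (b), suppose that \(\lambda\le(\log N)^{2C}\). Let \(V\) be a nontrivial irreducible unitary \(G\)-module of the least degree \(d\). We first show that
\begin{equation}\label{degree}
\log d\ge cN/m.
\end{equation}
There is a subgroup \(P_0\) of index at most \(p\) in \(P\) with an invariant subspace of dimension \(td\), where \(2/3p\le t\le2/3\).
Indeed, either a sum of \(P\)-constituents will do, or one constituent has dimension above \(2d/3\) and is induced from a subgroup of index \(p\).
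Let \(\Pi\) be the orthogonal projection on this subspace and let \(T=\Pi-t\). In the normalized Hilbert--Schmidt norm on \(\operatorname{End}V\) we have \(\|T\|^2\ge c\).

For \(B\le G\) let \(\rho_B\) be the average of the rank one projections of the Hilbert space \(\operatorname{End}V\) on the unit vectors \(b\in B\).
Its entropy \(\mathbf S(B)=-\operatorname{tr}\rho_B\log\rho_B\) lies between \(0\) and \(2\log d\). Suppose that \(|G:B|\le e^{N/2}\).
Since \(T\) is traceless, Lemma~\ref{entropy}(b) for \(G/B\) gives \(g\) with \(\|\E_{b\in B}T^{gb}\|^2\le\|T\|^2/2\). Put \(B'=B\cap P_0^g\).
The contraction \(Y\mapsto T^gYT^g\) has expectation \(\|\E_{b\in B}T^{gb}\|^2\) in the state \(\rho_B\), and expectation \(\|T\|^2\) in the state \(\rho_{B'}\).
So \(\|\rho_B-\rho_{B'}\|_1\ge c\). Moreover, \(\rho_B\) is the average of the left \(B\)-translates of \(\rho_{B'}\). The quantum Pinsker inequality~\cite[Chapter~5]{W} now gives
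\[ \mathbf S(B)-\mathbf S(B')=\operatorname{tr}\rho_{B'}(\log\rho_{B'}-\log\rho_B)\ge\tfrac12\|\rho_B-\rho_{B'}\|_1^2\ge c. \]
Starting from \(B=G\), we can repeat this \(\lfloor N/4m\rfloor\) times, which proves~\eqref{degree}.

Now let \(A<G\) have index at most \(e^{nm}\), let \(0<a\le m\), and put \(k=\lceil2m/a\rceil\). Assume that \(k^2n^2\lambda\le m/4\).
Let \(\epsilon\) be the density of \(\Gamma=\{\omega:\iota(A,\omega)>a\}\). We claim that
\begin{equation}\label{tail}
\epsilon\le32d^{-1/k}\le32e^{-ca/\lambda}.
\end{equation}
The second inequality follows from~\eqref{degree}. Suppose that the first one fails, so that \((\epsilon/2)^k\ge16/d\).
Take independent uniform \(g_1,\dots,g_k\in G\), and put \(A_i=g_iAg_i^{-1}\).
For a set \(\Delta\subseteq\Omega\) of density \(\sigma\), the density of \(\Delta\cap g_i\Gamma\) has mean \(\sigma\epsilon\) and, by Schur orthogonality, variance at most \(\sigma\epsilon/d\).
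So it is below \(\sigma\epsilon/2\) with probability at most \(4/\sigma\epsilon d\). Applying this \(k\) times, we find that \(\bigcap g_i\Gamma\ne\emptyset\) with probability at least \(3/4\).

Let \(I=k\log|G:A|-\log|G:\bigcap A_i|\ge0\). Lemma~\ref{entropy}(a) for \(G/A\), applied to each of the groups \(A_1\cap\dots\cap A_{i-1}\), gives \(\E I\le k^2n^2\lambda\le m/4\).
Hence for some choice of the \(g_i\) we have \(I\le m\), and there is a point \(\omega\in\bigcap g_i\Gamma\).
But \(|G_\omega:G_\omega\cap A_i|=|G:A|e^{-\iota(A_i,\omega)}\), and so \(I>ka-m\ge m\). This contradiction proves~\eqref{tail}.

Finally, put \(\Lambda=(\log N)^{2C+1}\) and \(a_j=m\Lambda^{j-n-1}\) for \(1\le j\le n\). By (a), the estimate~\eqref{tail} applies to each \(a_j\) when \(N\) is large.
Since \(a_1/\lambda\) is large and \(a_{j+1}/\lambda\ge a_j\log N\), it contradicts Lemma~\ref{traj}.
\end{proof}

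\step{Step 2. The choice of a counterexample.}
For a prime \(r\mid n\), let \(f_r(H)\) be the largest order of a \(2\)-generator \(r\)-subgroup of \(H\).
Let \(h_r(H)\) be the largest \(i\) such that \(r\) divides \(|T_i|\) for a soluble subgroup \(T\le H\), or \(0\) if there is no such \(i\).
Here \(T_1=T\) and \(T_{i+1}\) is the nilpotent residual of \(T_i\).
These numbers do not increase on passing to sections, and they are bounded by (Z) and (HH).

Suppose that there are infinitely many simple groups of exponent dividing \(n\).
Among the vectors \((f_r,h_r)_{r\mid n}\) shared by infinitely many of them choose a minimal one, in the coordinatewise order.
Call a nonabelian simple group \emph{large} if it has this vector. Fix a large group \(G_0\) for which \(N=\log|G_0|\) is sufficiently big in terms of \(n\).
\emph{In Steps 2--6 all groups are sections of \(G_0\).}
The simple sections which are not large belong to a finite list independent of \(G_0\), and they have no large sections.
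Fix a prime \(p\) with \(h_p(G_0)\) maximal, and a prime \(q\ne p\).

Let \(\nu(H)\) be the sum of \(\log|L|\) over the large composition factors \(L\) of \(H\). It is additive in extensions and does not increase on passing to sections.
Let \(\nu_0\) be the maximum of \(\log|\Aut L|\) over the finite list above.
Let \(\mu(H)\) be the maximum of \(\nu(X)\) over the almost simple sections \(X\) of \(H\), or \(0\) if there are none, and put \(\varphi(H)=\sqrt{\mu(H)}\).
Call \(H\) \emph{tame} if \(\mu(H)\le\nu_0\). The composition factors of tame groups have order at most some \(\beta\) depending only on \(n\).

If \(X\) is almost simple with large socle \(L\), and \(L\nleq Y\le X\), then
\begin{equation}\label{gap}
\varphi(Y)\le\varphi(X)-1/6n.
\end{equation}
Indeed, \(YL\) is quasiprimitive on the cosets of \(Y\). So Proposition~\ref{index}(a) gives \(\nu(YL)-\nu(Y)\ge\log|YL:Y|\ge\sqrt{\nu(YL)}/3n\).

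\begin{lemma}\label{large}
(a) If \(P\) is an \(r\)-subgroup of \(H\) and \(r\ne p\), then \(\nu(N_H(P)/C_H(P))=0\).

(b) A minimal normal subgroup which is a product of large groups is simple.
\end{lemma}
\begin{proof}
(a) Otherwise choose a minimal \(Y\le N_H(P)\) mapping onto a large group with kernel containing \(C_Y(P)\). The kernel lies in the Frattini subgroup of \(Y\), so it is nilpotent.
Hence there is a soluble \(T\le Y\) such that the image of \(T_h\) has order divisible by \(p\), where \(h=h_p(G_0)\).
The soluble group \(PT\) has Fitting height at most \(h\), so \(T_h\le F(PT)\). Thus the \(p\)-elements of \(T_h\) centralize \(P\) and lie in the kernel, a contradiction.

(b) Otherwise, for some prime \(r\), an \(r\)-element \(x\) permutes \(r\) simple factors \(L_1,\dots,L_r\) cyclically. It normalizes a Sylow \(r\)-subgroup \(S_1\times\dots\times S_r\) of their product.
Choose \(a,b\in S_1\) generating a group of order \(f_r(L_1)=f_r(G_0)\), and put \(y=ab^x\).
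The subgroup \(\langle y,y^{x^{-1}}\rangle\) projects onto \(\langle a,b\rangle\) and does not contain \(x\). So the \(r\)-group \(\langle x,y\rangle\) has order greater than \(f_r(G_0)\), which is impossible.
\end{proof}

A \emph{large component} of \(H\) is a perfect subnormal subgroup \(L\) such that \(L/O_p(L)\) is quasisimple with large simple quotient \(\bar L\).
All proper normal subgroups of \(L\) are soluble. Modulo the soluble radical of \(H\), distinct large components become distinct components.
So their commutator is soluble, and by Lemma~\ref{large}(b) \emph{every large component is normal}. We write \(\Aut_H(\bar L)=H/C_H(\bar L)\).

\begin{lemma}\label{comp}
(a) Let \(H_1\le H\), and let \(H_1/C_1\) be almost simple with \(\nu(H_1/C_1)>\nu_0\). Then \(H\) has a large component \(L\) with \(C_{H_1}(\bar L)\le C_1\).
In particular, if \(H\) is not tame, then \(\mu(H)=\nu(\Aut_H(\bar L))\) for some large component \(L\).

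(b) If \(L\) is a large component of \(H\), and \(U\) is a \(q\)-subgroup of \(C_H(\bar L)\), then \(\mu(C_H(U))\ge\nu(\Aut_H(\bar L))\).
\end{lemma}
\begin{proof}
(a) Fix a chief series of \(H\) and consider its factors which are not \(p\)-groups. The intersection of their centralizers is soluble.
On the other hand, normal subgroups of \(H_1\) not contained in \(C_1\) have insoluble intersection.
So there is a lowest such factor \(V=H^+/H^-\) with \(C_{H_1}(V)\le C_1\). By Lemma~\ref{large}(a), \(V\) is a product of nonabelian simple groups \(V_i\).

Apply the Frattini argument to a nontrivial Sylow \(r\)-subgroup of \(V\) with \(r\ne p\). By Lemma~\ref{large}(a), the permutation group induced on the \(V_i\) has no large sections.
Hence the subgroup \(H_2\le H_1\) normalizing every \(V_i\) has an almost simple image in \(H_1/C_1\) with the same value of \(\nu\).
Some \(C_{H_2}(V_i)\) lies in \(C_1\), so this image is a section of \(\Aut V_i\). Thus \(V_i\) is large, and \(V=V_i\) by Lemma~\ref{large}(b).

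By the choice of \(V\), the centralizer in \(H\) of each lower factor \(V'\) that is not a \(p\)-group acts nontrivially on \(V\). So \(H^+\cap\bigcap_{V'}C_H(V')\) covers \(V\).
Let \(L\) be the last term of its derived series. Then \(L\cap H^-\) is soluble, and the perfect group \(L\) centralizes \(F(L/O_p(L))\).
Hence \(L/O_p(L)\) is quasisimple with \(\bar L\cong V\), as required.

(b) We may assume that \(U\) is Sylow in \(C_H(\bar L)\). Then \(N_H(U)\) covers \(\Aut_H(\bar L)\), and Lemma~\ref{large}(a) applies.
\end{proof}

The next lemma does not depend on the choice of \(G_0\).

\begin{lemma}\label{series}
Let \(\beta\) be given, and let \(H\) range over the groups whose composition factors have order at most \(\beta\).

(a) \(H\) has a normal series of \((n,\beta)\)-bounded length in which each factor is nilpotent or embeds in a direct product of groups of order at most \(\beta!\).

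(b) There are characteristic subgroups \(H=\kappa_0(H)\ge\dots\ge\kappa_t(H)=1\), with \(t\) depending only on \(n\) and \(\beta\), such that
every factor is quasinilpotent, and \(H_1\le H\) implies \(\kappa_i(H_1)\le\kappa_i(H)\).
\end{lemma}
\begin{proof}
(a) We use induction on \(n\). By (HH) we may assume that the soluble radical is trivial. Let \(L_i\) be the components.
The subgroup normalizing all of them embeds in \(\prod\Aut L_i\). For a prime \(r\mid n\), consider the permutation group induced on those \(L_i\) whose order is divisible by \(r\).
Its exponent divides \(n/r\). Otherwise an \(r\)-element \(x\) has a cycle of length \(n_r\), the \(r\)-part of \(n\); for \(y\) of order \(r\) in a component on this cycle, \(xy\) then has order \(rn_r\).
Induction applies to each of these permutation groups, and (a) follows.

(b) Let \(X\) be the nilpotent residual of \(H\), and let \(X_b\) be the intersection of its normal subgroups of index at most \(b\).
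Pass from \(H\) through \(X=X_1,X_2,\dots,X_{\beta!}\), and repeat the procedure with the last group. By (a), a bounded number of rounds reaches \(1\). All these operations preserve inclusions.
In a quotient of \(X\) of order \(b\), the image of \(X_{b-1}\) is trivial or minimal normal. So \(X_{b-1}/X_b\) is quasinilpotent.
\end{proof}

\step{Step 3. Short elements.}
Put \(s=C_0\log N\), where \(C_0\) is sufficiently large in terms of \(n\), and put \(\delta=s^{20}\).
The \emph{level} of a subgroup \(R\) in a \(q\)-group \(Q\) is \(\log|Q:R|\). The level of an element of \(Q\) is the level of its centralizer in \(Q\).
For an element \(g\) of an overgroup, \(\ell_Q(g)\) is the level of \(Q\cap Q^g\) in \(Q\).
This function is subadditive, and it is invariant under inversion and under multiplication by \(Q\) on either side. Call \(g\) \emph{short} for \(Q\) if \(\ell_Q(g)\le s\).

\begin{lemma}\label{baker}
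Let \(Q\) be a Sylow \(q\)-subgroup of \(H\), and let \(A,B\) be subgroups containing \(Q\). If the set \(AB\) contains all short elements, then \(AB=H\).
\end{lemma}
\begin{proof}
The complement of \(AB\) is a union of double cosets \(QgQ\), and \(|QgQ|/|Q|\) is a power of \(q\) exceeding \(e^s\).
The integers \(|H|/|Q|\) and \(|AB|/|Q|=|A||B|/(|A\cap B||Q|)\) are prime to \(q\), and their prime divisors divide \(n\).
So their ratio \(u\) is as in (Y), with \(|e_i|\le2N\), and \(v_q(u-1)>s/\log q\). For large \(C_0\) this forces \(u=1\).
\end{proof}

In particular, a subgroup containing all short elements is the whole group.

\begin{lemma}\label{amalgam}
Let \(Q\) be a Sylow \(q\)-subgroup of \(H\), and let \(W\le D\trianglelefteq Q\). Let \(Y,Y_1\) be subgroups normalized by \(Q\) such that \(D^g\le Y\) and \(Y^g\le Y_1\) for all short \(g\).
Suppose that for every \(g\in H\), the inclusions \(W^g\le Q\) and \(W\le Q^g\) imply \(W^g\le D\). Then the normal closure of \(W\) in \(H\) lies in \(Y_1\).
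\end{lemma}
\begin{proof}
Let \(\Sigma\) be the set of short \(g\) with \(D^g\le Q\) and \(D\le Q^g\). It is symmetric and contains \(Q\).
Given a short element, choose \(g\) in its \((Y,Y)\)-double coset with \(R=Q\cap Q^g\) largest.
The \(q\)-group \(RD^g\) lies in \(QY\), so \((RD^g)^y\le Q\cap Q^{gy}\) for some \(y\in Y\). By maximality \(D^g\le Q\). The same applies to \(g^{-1}\), so \(g\in\Sigma\).
Thus all short elements lie in \(Y\Sigma Y\subseteq Y_1\Sigma\), and Lemma~\ref{baker} gives \(H=\langle\Sigma\rangle Y_1\).

We have \(W^\gamma\le D\) for all \(\gamma\in\langle\Sigma\rangle\), by induction on word length.
Indeed, the induction hypothesis and the definition of \(\Sigma\) put both \(W^\gamma\) and \(W^{\gamma^{-1}}\) in \(Q\), so the assumption applies. Since \(D\le Y_1\), the lemma follows.
\end{proof}

We record four elementary facts. Let \(R\) be a \(q\)-subgroup of \(H\).
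\begin{itemize}
\item[(F1)] An \(R\)-invariant \(r\)-subgroup of \(H\), where \(r\ne q\), is generated by its centralizers of subgroups of level at most \(s\) in \(R\).
If \(H\) is tame, then each component of \(H\) is centralized by such a subgroup.
\end{itemize}
For the first assertion, coprime action reduces us to an irreducible module, whose dimension is at most \(2N\). Over the algebraic closure it is monomial,
so a subgroup of index at most \(2nN\) fixes a nonzero vector. For the second, there are at most \(2N\) components, each with at most \(\beta!\) automorphisms.
\begin{itemize}
\item[(F2)] If \(H\) is tame and \(R\) is Sylow, then \(H\) has a composition series with transversals consisting of short elements.
\end{itemize}
Indeed, if \(h\) centralizes \(R'\le R\) modulo a normal subgroup \(X\), then \(R'^{hx}\le R\) for some \(x\in X\), by Sylow's theorem in \(RX\).
So (F1) provides short transversals inside each chief factor which is not a \(q\)-group. The remaining chief factors are covered by \(R\).
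\begin{itemize}
\item[(F3)] If \(U\trianglelefteq R\) and \(\log|U|\ge\delta/2\), then \(U\) has an elementary abelian subgroup, normal in \(R\), of any given rank up to \(s^9+1\).
Its elements have level at most \(\log q\) times this rank.
\end{itemize}
Indeed, a maximal abelian subgroup of \(U\) among those normal in \(R\) is self-centralizing in \(U\). If it has order \(q^a\), then \(|U|\le q^{a+a^2}\), and its rank is at least \(a/\log_2n\).
\begin{itemize}
\item[(F4)] Let \(A_1,A_2\le R\) be elementary abelian of rank at least \(3x+k^2+k\), with normalizers of level at most \(x\) in \(R\).
Then there are commuting subgroups \(B_i\le A_i\) of rank \(k\) such that the elements of \(B_1B_2\) have level at most \(2x+2k\log q\).
\end{itemize}
To see this, let \(R_0\) be the intersection of the two normalizers. Choose \(B_1\le A_1\cap R_0\) and then \(B_2\le A_2\cap C_{R_0}(B_1)\), both normal in \(R_0\).

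The next lemma is the easy case of the signalizer functor theorem.

\begin{lemma}\label{signal}
Let \(A\) be an elementary abelian \(q\)-subgroup of \(H\) of rank at least \(k+2\), and let \(r\ne q\). For each \(B\le A\) of rank at least \(k\), let \(\theta(B)\) be an
\(A\)-invariant \(r\)-subgroup of \(C_H(B)\), with \(C_{\theta(B)}(B')\le\theta(B')\) for all such \(B,B'\).
Then the \(\theta(B)\) generate an \(r\)-group. For any \(A'\le A\) of rank greater than \(k\), this group is generated by the \(\theta(B)\) with \(B\le A'\).
\end{lemma}
\begin{proof}
The last assertion holds because \(\theta(B)\) is generated by its centralizers of hyperplanes of \(A'\).
Call an \(A\)-invariant \(r\)-subgroup \(X\) admissible if \(C_X(B)\le\theta(B)\) for all hyperplanes \(B\) of \(A\). Every \(\theta(B)\) is admissible.
Suppose that \(X_1\ne X_2\) are maximal admissible subgroups, with \(D=X_1\cap X_2\) as large as possible.
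Choose hyperplanes \(B_i\) whose centralizers in \(N_{X_i}(D)\) are not contained in \(D\). Both centralizers lie in \(\theta(B_1\cap B_2)\).
The group \(DN_{\theta(B_1\cap B_2)}(D)\) is admissible by coprime action. A maximal admissible overgroup of it meets both \(X_i\) in more than \(D\), so it equals both, a contradiction.
\end{proof}

\begin{lemma}\label{span}
Fix a subnormal series of \(H\), and for each factor a transversal containing \(1\). An \(H\)-module of dimension \(d\) generated by a vector \(v\)
is spanned by the vectors \(vt_1\cdots t_j\), where \(j\le\log_2d\) and the \(t_i\) belong to the transversals.
\end{lemma}
\begin{proof}
We use induction on the length of the series. Let \(H_1\trianglelefteq H\) be its next term, and let \(V_0\) be the \(H_1\)-module generated by \(v\).
Add to \(V_0\), one at a time, the modules \(V_0t\) with \(t\) in the top transversal. Each new quotient is generated over \(H_1\) by \(vt\),
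and has dimension at most \(\min(\dim V_0,d-\dim V_0)\le d/2\). Apply induction to \(V_0\) and to these quotients.
\end{proof}

\step{Step 4. Tame centralizers.}

\begin{lemma}\label{balance}
Let \(H\) be tame, let \(R\) be a \(q\)-subgroup, and let \(K\le C_H(R)\). Let \(R'\) range over the subgroups of level at most \(s\) in \(R\).

(a) If \(r\ne q\) and \(K\le O_r(C_H(R'))\) for all \(R'\), then \(K\le O_r(H)\).

(b) If \(K\) is perfect and \(K\le E(C_H(R'))\) for all \(R'\), then \(K\le E(H)\). If \(K\) is a component of every \(C_H(R')\), then it is a component of \(H\).
\end{lemma}
\begin{proof}
In (a) we may assume by coprime action that \(O_r(H)=1\). In both parts \(K\) centralizes \(F(H)\): use the \(P\times Q\) lemma for \(O_q(H)\) and (F1) for the other primes.
By (F1), each component \(L\) of \(H\) is a component of some \(C_H(R')\). In (a) it follows that \(K\) centralizes \(F^*(H)\), so \(K=1\).
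In (b) it follows that \(K\) induces inner automorphisms on each \(L\), so \(K\le F^*(H)\), and hence \(K\le E(H)\).
For the last assertion take \(L\) not centralized by \(K\). Both are components of some \(C_H(R')\), so \(K=L\).
\end{proof}

\begin{proposition}\label{tame}
Let \(G\) be almost simple with a Sylow \(q\)-subgroup \(Q\). If \(C_G(b)\) is tame for every \(b\in Q\) of order \(q\) and level at most \(\delta\), then \(\log|Q|\le\delta\).
\end{proposition}
\begin{proof}
Suppose that \(\log|Q|>\delta\), and write \(\ell=\ell_Q\). A subgroup \(R\le Q\) of level at most \(\delta\) has a central element of order \(q\), so \(C_G(R)\) is tame.
Let \(i(x)\) be the largest \(i\) such that \(\kappa_i(C_G(R))\ne1\) for some \(R\) of level at most \(x\).
This function is nondecreasing and bounded. So there is \(x\) with \(s^7\le x\le s^8\) and \(i(x)=i(10x)=i\).

Put \(\kappa(R)=\kappa_i(C_G(R))\). For \(R\) of level at most \(10x\), the group \(\kappa(R)\) is normal in \(F^*(C_G(R))\), and it can only grow when \(R\) is decreased.
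It is nontrivial for some \(R\) of level at most \(x\). Either some \(\kappa(R)\) with \(R\) of level at most \(5x\) has a component, or all of these groups are nilpotent.
In both cases we obtain \(R_1\le Q\) of level at most \(5x\) and \(1\ne K\le C_G(R_1)\) such that, with \(R\) ranging over the subgroups of level at most \(4x\) in \(R_1\), one of the following holds:
\begin{itemize}
\item[(I)] \(K\) has prime order \(r\ne q\), and \(K\le O_r(C_G(R))\) for all \(R\);
\item[(II)] \(K\) is perfect, and \(K\le E(C_G(R))\) for all \(R\);
\item[(III)] \(K\) has order \(q\), and \(K\le O_q(C_G(R))\) for all \(R\).
\end{itemize}

\emph{Cases (I) and (II).} Put \(k=\lceil2s\rceil\), so that a subgroup of level at most \(s\) in an elementary abelian \(q\)-group has corank less than \(k\).
Call an elementary abelian \(q\)-subgroup \(A\le G\) suitable if it has rank at least \(4k\) and \(C_G(a)\) is tame for all \(a\in A^\#\).
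We define subgroups \(\Theta(A)\), compatibly with conjugation, so that \(\Theta(A')=\Theta(A)\) for suitable \(A'\le A\).

In case (I) put \(\theta(B)=\bigcap_{b\in B^\#}O_r(C_G(b))\) for \(B\le A\) of rank at least \(k\).
Lemma~\ref{balance}(a), with \(H=C_G(b')\) and \(R=B\), shows that \(\theta(B)\cap C_G(b')\le O_r(C_G(b'))\) for all \(b'\in A^\#\).
So Lemma~\ref{signal} applies. Let \(\Theta(A)\) be the \(r\)-group generated by the \(\theta(B)\).

In case (II) let \(\mathcal L(A)\) be the set of subgroups \(L\) for which there is \(B\le A\) of rank \(k\) such that \(L\) is a component of \(C_G(b)\) for all \(b\in B^\#\).
For such \(L\), the subgroup \(C_A(L)\) has corank less than \(k\) by (F1). By Lemma~\ref{balance}(b), \(L\) is a component of \(C_G(b')\) for all \(b'\in C_A(L)^\#\).
Hence \(\mathcal L(A')=\mathcal L(A)\) for suitable \(A'\le A\). Also any two members of \(\mathcal L(A)\) are components of one centralizer, so distinct members commute.
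Let \(\Theta(A)\) be their product.

By (F3) choose elementary abelian normal subgroups \(A_0\le A\) of \(R_1\), of ranks \(4k\) and \(\lceil s^9\rceil\). They are suitable.
For \(b\in A_0^\#\), Lemma~\ref{balance} with \(H=C_G(b)\) and \(R=C_{R_1}(b)\) gives \(K\le O_r(C_G(b))\) in case (I), and \(K\le E(C_G(b))\) in case (II).
So in case (I) we have \(\Theta(A_0)\ne1\).

The same holds in case (II). Choose \(b\in A_0^\#\) and the product \(J\) of an \(A_0\)-orbit of components of \(C_G(b)\), with \([J,K]\ne1\) and \(|J|\) maximal.
Since \(A_0\) centralizes \(K\), we have \(J=[J,K]\). For \(b'\in C_{A_0}(J)^\#\) this gives \(J\le E=E(C_G(b'))\).
The components of \(J\) are then components of \(C_E(b)\). So they lie in the product \(J'\) of a single \(A_0\)-orbit of components of \(E\), and \(J=J'\) by maximality.
By (F1), \(C_{A_0}(J)\) has rank at least \(k\). Thus the components of \(J\) belong to \(\mathcal L(A_0)\).

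Now let \(g\) be short. The group \(A^g\cap Q\) is normalized by \(R_1^g\cap Q\), which has level at most \(5x+s\).
Apply (F4) to \(A\) and \(A^g\cap Q\), with rank \(4k\). We get
\[ \Theta(A)=\Theta(B_1)=\Theta(B_1B_2)=\Theta(B_2)=\Theta(A^g\cap Q)=\Theta(A)^g. \]
By Lemma~\ref{baker}, \(\Theta(A)\) is a nontrivial normal subgroup of \(G\). It is an \(r\)-group or a central product of components of tame groups.
This is impossible, since \(G\) is almost simple and \(|G|>e^\delta\).

\emph{Case (III).} For a \(q\)-subgroup \(S\), let \(Z_S\) be the group of elements of order dividing \(q\) in \(Z(S)\) which lie in \(O_q(C_G(S'))\) for all \(S'\) of level at most \(4x\) in \(S\).
Then \(K\le Z_{R_1K}\). If \(S\) is normal in a \(q\)-group \(S^+\), then \(C_{Z_S}(S^+)\le Z_{S^+}\), because \(C_G(S')\le C_G(S'\cap S)\).
Ascending to a Sylow subgroup and conjugating, we find \(1\ne z\in Z_Q\).

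We claim that \(z\in Q^g\) whenever \(\ell(g)\le s^3\). Otherwise put \(R_*=Q\cap Q^g\). Choose Sylow subgroups \(P_1,P_2\) containing \(R_*\), with \(z\in P_1\setminus P_2\) and \(R=P_1\cap P_2\) as large as possible.
The \(q\)-group \(E=\langle z^{P_1}\rangle\) is generated by a normal set, so it has a subnormal series whose factors are generated by members of this set.
Apply Lemma~\ref{span} to the permutation module of \(E\) on the cosets of \(R\) in \(RE\). Since \(N_{RE}(R)>R\), we obtain
\(w\in N_{P_1}(R)\setminus R\) which is a product of at most \(2s^3\) powers of elements \(z^{u_i}\), \(u_i\in P_1\).

Let \(S=R\cap\bigcap_iR_*^{u_i}\). For \(h\in N_G(R)\), the group \(S\cap S^h\) has level at most \(6s^6\le4x\) in \(P_1\), and hence in each \(Q^{u_i}\).
So \(w\in O_q(C_G(S\cap S^h))\). As \(w^h\) also centralizes \(S\cap S^h\), the group \(\langle w,w^h\rangle\) is a \(q\)-group. By the Baer--Suzuki theorem, \(w\in O_q(N_G(R))\).
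Thus some Sylow subgroup \(P_3\) contains \(w\) and \(N_{P_2}(R)\). It meets both \(P_1\) and \(P_2\) in more than \(R\).
Whether or not \(z\in P_3\), this contradicts the choice of \(P_1,P_2\), and the claim is proved.

Put \(W_j=\langle z^g:\ell(g)\le j\rangle\). Since \(z\in Z(Q)\), the claim shows that \(W_j\) is an elementary abelian normal subgroup of \(Q\) for \(j\le s^3/2\).
Let \(W=W_{2s}\). We next show that \(W^g\le Q\) and \(W\le Q^g\) imply \([W,W^g]=1\).

Otherwise there are \(z_1=z^{g_1}\) and \(z_2=z^{g_2g}\), with \(\ell(g_i)\le2s\), such that \(b=[z_1,z_2]\ne1\).
Then \(b\in W\cap W^g\). Being a product of two \(Q\)-conjugates of \(z_1^{\pm1}\), the element \(b\) has level at most \(4s\) in \(Q\), and similarly in \(Q^g\).
The group \(H=C_G(b)\) is tame and contains \(z_1\) and \(z_2\). Choose a Sylow \(q\)-subgroup \(S\) of \(H\) and \(y\in H\) with \(C_Q(b)\le S\) and \(C_{Q^g}(b)\le S^y\).
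Comparing indices in \(S\) gives \(\ell(gy^{-1})\le8s\), and \(\ell(h)\le\ell_S(h)+8s\) for \(h\in H\). So \(z_3=z_2^{y^{-1}}\) satisfies
\begin{equation}\label{near}
z_3^h\in W_{s^3/2}\quad\text{whenever } h\in H \text{ and } \ell_S(h)\le2s^2.
\end{equation}

It follows that \(z_3\in O_q(H)\). Indeed, work in \(\bar H=H/O_q(H)\). By (F1), each \(O_r(\bar H)\) is generated by images of elements \(h\) short for \(S\).
For these, \([z_3,h]\) is a \(q\)-element by~\eqref{near}, so its image is trivial. Each component \(L\) of \(\bar H\) consists of images of short elements.
So \([L,\bar z_3]\) is abelian, and hence trivial. Thus \(\bar z_3\) lies in the \(q'\)-group \(Z(F^*(\bar H))\), and \(\bar z_3=1\).

Apply Lemma~\ref{span} and (F2) to the Frattini quotient of the \(q\)-group \(\langle z_3^H\rangle\), which has dimension at most \(2N\).
We find that this group is generated by conjugates \(z_3^h\) with \(h\) a product of at most \(2s\) elements short for \(S\).
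By~\eqref{near} it lies in the abelian group \(W_{s^3/2}\). But it contains \(z_2\), while \(z_1\in W_{s^3/2}\), so \(b=1\), a contradiction.

Now Lemma~\ref{amalgam} applies with \(D=C_Q(W)\), \(Y=C_G(W_s)\) and \(Y_1=C_G(W_0)\). It shows that \(z\) centralizes its normal closure, which contains the socle of \(G\).
This final contradiction proves the proposition.
\end{proof}

\step{Step 5. Terminal components.}
Let \(U\) be a \(q\)-subgroup of \(G\), and let \(K\) be a large component of \(C_G(U)\).
For \(w\in U\), say that \(K\) is \emph{terminal at} \(w\) if \(C_G(w)\) has a large component \(K_w\) with \(K_w=KO_p(K_w)\).

\begin{proposition}\label{terminal}
Let \(G\) be almost simple, let \(\log|U|>\delta\), and let \(\nu(\Aut_{C_G(U)}(\bar K))=\mu(C_G(U))\).
Suppose that \(\mu(C_G(U'))<\mu(C_G(U))\) for all \(q\)-subgroups \(U'\le G\) with \(|U'|>|U|\).
Then \(K\) is not terminal at some element of order \(q\) and level at most \(\delta\) in \(U\).
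\end{proposition}
\begin{proof}
Call these elements good, and suppose that \(K\) is terminal at all of them.

\emph{Construction of a subgroup \(M\).} For good \(w\) put \(Y_w=[O_p(C_G(w)),K]\). As \(K\) is perfect, \(Y_w=[Y_w,K]\).
The group \(KY_w\) is an insoluble normal subgroup of \(K_w\), so \(K_w=KY_w\). Hence \(Y_w=[O_p(C_G(w)),K_w]\) is normal in \(C_G(w)\).
Any \(K\)-invariant \(p\)-subgroup \(Y=[Y,K]\) of \(C_G(w)\) lies in \(K_w\), hence in \(O_p(K_w)\), hence in \(Y_w\).

Let \(A\le U\) be elementary abelian of rank at least \(5\), with all elements of \(A^\#\) good. For \(B\le A\) of rank at least \(3\), put \(\theta(B)=\prod_{b\in B^\#}C_{Y_b}(B)\).
This is a product of \(A\)-invariant normal \(p\)-subgroups of \(C_G(B)\). We claim that
\begin{equation}\label{bal}
C_{Y_w}(B)\le\theta(B)\quad\text{for all } w\in A^\#.
\end{equation}
Write \(Y=Y_w\) and \(Y(b)=[C_Y(b),K]\le Y_b\). Let \(\mathfrak L\) be the graded Lie ring of the lower central series of \(Y\).
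For a \(p'\)-element \(x\in K\) put \(\mathfrak L_x=[\mathfrak L,x]\). Since \(\mathfrak L=\mathfrak L_x\oplus C_{\mathfrak L}(x)\), the sum \(\mathfrak L_x+[\mathfrak L_x,\mathfrak L_x]\) is an ideal.
As \(Y=[Y,K]\) and \(K\) is generated by \(p'\)-elements, the sum of these ideals contains the component of degree one. So it is all of \(\mathfrak L\).

Now \(\mathfrak L_x\) is spanned by homogeneous elements, each fixed by some hyperplane \(B'\) of \(B\). Such an element lifts to \(\bigcap_{b\in B'^\#}Y(b)\), and two hyperplanes meet nontrivially.
Therefore every lower central factor of \(Y\) is spanned by images of elements of the groups \(Y(b)\), \(b\in B^\#\). Taking \(B\)-fixed points in each factor gives~\eqref{bal}.

By~\eqref{bal} and coprime action, Lemma~\ref{signal} applies, and the \(\theta(B)\) generate the \(p\)-group \(\langle Y_a:a\in A^\#\rangle\).
So \(K_A=\langle K_a:a\in A^\#\rangle\) is perfect, with \(K_A=KO_p(K_A)\). It does not change when \(A\) is replaced by a subgroup of rank at least \(5\).

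By (F3) fix \(A\trianglelefteq U\) of rank \(\lceil s^4\rceil\). Put \(K_*=K_A\) and \(M=N_G(K_*)\). Then \(K_*\) is a large component of \(M\).
Also \(M\ne G\), for otherwise \(K_*=K\) would be the socle, which \(U\) does not centralize. We claim that
\begin{equation}\label{uniq}
C_G(w)\le M\quad\text{for all } w\in U \text{ of order } q \text{ and level at most } s^3.
\end{equation}
Let \(S\) be a Sylow \(q\)-subgroup of \(C_G(w)\) containing \(U_1=C_U(w)\). The normal subgroup \(C_S(\bar K_w)\) of \(S\) contains \(U_1\).
It has order at most \(|U|\), by Lemma~\ref{comp}(b) and our hypothesis on \(U\).
So if \(g\in C_G(w)\) is short for \(S\), then \(U_2=U_1\cap U_1^{g^{-1}}\) and \(U_2^g\) have level at most \(3s^3\) in \(U\).
Put \(A'=A\cap U_2\). Then \(A'^g\) is normal in \(U_2^g\), and (F4) gives \(K_{A'^g}=K_*\).

For \(v\in A'^\#\), both \(K_v^g\) and \(K_{v^g}\) are large components of \(C_G(v^g)\). They contain \(K^g\) and \(K\) respectively, and \([K,K^g]\) covers \(\bar K_w\). So they coincide.
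Thus \(K_*^g=K_{A'}^g=K_{A'^g}=K_*\). Lemma~\ref{baker} in \(C_G(w)\) now gives~\eqref{uniq}.

\emph{The subgroup \(M\) contains all short elements.} Let \(R\) be a Sylow \(q\)-subgroup of \(M\) containing \(U\).
Since \(C_G(U)\le M\), Lemma~\ref{comp}(b) and our hypothesis give \(U=C_R(\bar K_*)\trianglelefteq R\).
By (F3) choose an elementary abelian \(V_1\le U\), normal in \(R\), of rank \(\lceil s^2\rceil\).
An element of \(R\) has Jordan blocks of size at most \(n\) on \(V_1\), so it fixes at least \(|V_1|^{1/n}\) vectors. Hence \(R\) has at least \(|V_1|^{1/n}\) orbits on \(V_1\).
There are at most \(s^2+2\) possible orbit lengths, so some length \(e^a\) occurs more than \(e^{6s}\) times. Let \(V\) be generated by the orbits of this length.
Then \(V\) is generated by elements of level \(a\) in \(R\), and \(|V|>e^{a+6s}\). By~\eqref{uniq}, \(C_G(v)\le M\) for all \(v\in V^\#\).

Write \(\ell=\ell_R\), a function on \(G\), and put
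\[ M_j=\bigcap_{\ell(h)\le j}M^h,\qquad W=\langle V^h\cap R:\ell(h)\le3s\rangle,\qquad D=R\cap M_{3s}. \]
Suppose that \(g\in M\) and \(W\le R^g\). Let \(\ell(h),\ell(h')\le3s\), and let \(u\in V\) have level \(a\).
The centralizer of \(u^{hg}\) in \(R^g\) has level at most \(a+3s\), while the subgroup \(V^{h'}\cap R\) of \(R^g\) has order greater than \(e^{a+3s}\).
So \(u^{hg}\) centralizes a nontrivial element of \(V^{h'}\), and hence lies in \(M^{h'}\). This proves that \(W^g\le M_{3s}\). In particular \(W\le D\).
Thus Lemma~\ref{amalgam} applies in \(M\), with \(Y=M_{2s}\) and \(Y_1=M_s\). The normal closure \(T\) of \(W\) in \(M\) therefore lies in \(M_s\).

Let \(h\in G\) be short for \(R\). Let \(L\le M\) be any perfect subgroup normalized by \(T\), with \(L/O_p(L)\) quasisimple. We claim that \(L\le M^h\).
If \([L,T]=L\), then \(L\le T\le M^h\). Otherwise the noncyclic group \(B=V^h\cap R\le T\) centralizes \(L/O_p(L)\).
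Then \(L\) is generated by the groups \(C_L(b)\), \(b\in B^\#\), and these lie in \(M^h\).

Taking \(L=K_*\), with \(h^{-1}\) in place of \(h\), gives \(K_*^h\le M\). The group \(T\le M^h\) normalizes \(K_*^h\), and so it normalizes all \(M\)-conjugates of \(K_*^h\).
By the claim, these conjugates lie in \(M^h\) and so normalize \(K_*^h\). Thus \(K_*^h\) is subnormal in \(M\). It is a large component, so it is normal, and \(M=M^h\).
Finally, \(K_*\) is a large component of \(N_G(M)\), so \(N_G(M)=M\) and \(h\in M\).

In particular \(N_G(R)\le M\), so \(R\) is Sylow in \(G\). Lemma~\ref{baker} gives \(M=G\), a contradiction.
\end{proof}

\step{Step 6. The orders of Sylow subgroups.}
Put \(\tau=12n\delta\).

\begin{proposition}\label{sylow}
Let \(G\) be almost simple.

(a) If \(U\ne1\) is a \(q\)-subgroup and \(C_G(U)\) is not tame, then
\[ \log|U|+\delta\le\tau\bigl(\varphi(G)-\varphi(C_G(U))\bigr). \]

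(b) A Sylow \(q\)-subgroup \(Q\) of \(G\) satisfies \(\log|Q|\le\tau\varphi(G)+\delta\).
\end{proposition}
\begin{proof}
(a) Take a counterexample \((G,U)\) with \(\Delta=\varphi(G)-\varphi(C_G(U))\) minimal, and subject to this with \(|U|\) maximal.
By~\eqref{gap} we have \(\tau\Delta\ge2\delta\), so \(\log|U|>\delta\). Put \(H_1=C_G(U)\), and choose a large component \(K\) of \(H_1\) with \(\nu(\Aut_{H_1}(\bar K))=\mu(H_1)\).
The hypotheses of Proposition~\ref{terminal} hold by the choice of \(U\). So \(K\) is not terminal at some \(w\in U\) of order \(q\) and level at most \(\delta\).

By Lemma~\ref{comp}(a), \(H=C_G(w)\) has a large component \(L\) with \(C_{H_1}(\bar L)\le C_{H_1}(\bar K)\).
Let \(X=\Aut_H(\bar L)\), and let \(Y\) be the image of \(H_1\) in \(X\). Then \(\varphi(Y)=\varphi(H_1)\).

Suppose that \(Y\) contains the socle \(\bar L\). The image of \(K\) is a nontrivial normal subgroup of \(Y\), so it contains \(\bar L\), and hence equals \(\bar L\).
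Thus \(U\) centralizes \(\bar L\), and \(C_L(U)\) covers \(\bar L\) by coprime action. The normal subgroup \([K,C_L(U)]\) of \(K\) is then insoluble, so it equals \(K\).
Hence \(K\le L\) and \(K\) is terminal at \(w\), a contradiction.

Now~\eqref{gap} shows that both \(\varphi(X)-\varphi(H_1)\) and \(\varphi(G)-\varphi(X)\) are at least \(1/6n\). Their sum is \(\Delta\), so both are less than \(\Delta\).
Put \(U_1=C_U(w)\) and \(U_2=C_{U_1}(\bar L)\), and note that \(w\in U_2\). The subgroup \(U_1/U_2\) of \(X\) centralizes \(Y\), and \(\varphi(C_G(U_2))\ge\varphi(X)\) by Lemma~\ref{comp}(b).
By the minimality of \(\Delta\),
\[ \log|U_1/U_2|+\delta\le\tau\bigl(\varphi(X)-\varphi(H_1)\bigr),\qquad \log|U_2|+\delta\le\tau\bigl(\varphi(G)-\varphi(X)\bigr). \]
The first inequality also holds when \(U_1=U_2\), by the choice of \(\tau\). Adding them and using \(\log|U|\le\log|U_1|+\delta\), we see that \((G,U)\) is not a counterexample.

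(b) We use induction on \(|G|\). By Proposition~\ref{tame} we may assume that \(H=C_G(b)\) is not tame for some \(b\in Q\) of order \(q\) and level at most \(\delta\).
Choose a large component \(L\) of \(H\) such that \(X=\Aut_H(\bar L)\) is not tame. A Sylow \(q\)-subgroup \(U\) of \(C_H(\bar L)\) contains \(b\), and \(\varphi(C_G(U))\ge\varphi(X)\).
By (a) and induction,
\[ \log|Q|\le\delta+\log|U|+\log|X|_q\le\tau\bigl(\varphi(G)-\varphi(X)\bigr)+\tau\varphi(X)+\delta. \qedhere \]
\end{proof}

Apply Proposition~\ref{sylow}(b) to \(G_0\), where \(\varphi(G_0)=\sqrt N\), for each prime \(q\ne p\). A Sylow \(p\)-subgroup \(P\) of \(G_0\) then satisfies
\[ \log|G_0:P|\le n(\tau\sqrt N+\delta)\le\sqrt N(\log N)^{21}. \]
This contradicts Proposition~\ref{index}(b). Hence only finitely many finite simple groups have exponent dividing \(n\).

\step{Step 7. Locally finite groups and the restricted Burnside problem.}
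Let \(\beta\) be the largest order of a finite simple group of exponent dividing \(n\).
In a simple locally finite group, every finite subgroup embeds in a finite simple section~\cite[Corollary~4.3]{KW}.
So if such a group has exponent dividing \(n\), all its finite subgroups have order at most \(\beta\), and the group is finite. This completes the proof of Theorem~\ref{main}.

Finally, let \(H\) be a finite \(d\)-generator group of exponent dividing \(n\), and descend along the series of Lemma~\ref{series}(a).
If a term has \((d,n)\)-bounded index, then it has a bounded number of generators by Schreier's formula.
If the next factor is nilpotent, its order is bounded by (Z). Otherwise it embeds in a direct product of groups of order at most \(\beta!\).
It has only boundedly many homomorphisms to such groups, so its order is again bounded.
The series has bounded length, so \(|H|\) is bounded in terms of \(d\) and \(n\). This proves Corollary~\ref{rbp}. \qed

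\end{document}
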